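\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\bE}{\mathbf E}\newcommand{\bF}{\mathbf F}
\newcommand{\bK}{\mathbf K}\newcommand{\bU}{\mathbf U}
\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}\newcommand{\IC}{\mathcal{IC}}
\newcommand{\p}{\mathfrak p}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}\newcommand{\GG}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}

\title[The quantum group and the affine Grassmannian]{A $q$-analogue of the action of the dual group on the cohomology of perverse sheaves on the affine Grassmannian}
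\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vasserot used first Chern classes to write down the action of the dual group $G^\vee$ on the cohomology of a $G(O)$-equivariant perverse sheaf on the affine Grassmannian. He asked for a $q$-analogue, as a global counterpart of the crystals of Braverman and Gaitsgory. We give one for every semisimple group $G$ and every such sheaf. Cohomology is replaced by loop-equivariant $K$-theory, and the cohomological degree by a growth condition at infinity on the torus. The determinant line bundle then yields Chevalley generators of $U_q(\mathfrak g^\vee)$. At $q=1$ they become Vasserot's operators. At $q=0$ we get the crystals of Braverman and Gaitsgory, and the global basis consists of self-dual classes.
\end{abstract}

\maketitle

\section{Notations and reminder on convolution varieties}

\subsection{}
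The affine Grassmannian of a complex semisimple group is a union of components of a product of Grassmannians of simple adjoint groups. So we take $G$ simple and adjoint, with maximal torus $T$, Weyl group $W$ and Grassmannian $\Gr$. Let $\Lambda$ and $\Phi$ be the weight lattice and the root system of $\mathfrak g^\vee$. The words \emph{root} and \emph{weight} refer to $\mathfrak g^\vee$. Let $\alpha_i,\omega_i,s_i$, $i\in I$, be the simple roots, the fundamental weights and the simple reflections. Normalize the invariant form so that $d_\alpha=(\alpha,\alpha)/2$ is $1$ on the set $\Phi_s$ of short roots. Put $\mu_\alpha=(\mu,\alpha)/d_\alpha$ and $I_s=\{i:\alpha_i\in\Phi_s\}$. Let $\theta$ be the dominant short root.

Let $\cP_G$ be the category of $G(O)$-equivariant perverse sheaves on $\Gr$ with complex coefficients. It is semisimple, with simple objects $\IC_\lambda$. The cohomology $H^*_c(\cS_\mu,\cE)$ of a semi-infinite orbit $\cS_\mu$ lies in degree $2\hgt\mu$, and $H^*(\Gr,\cE)=\bigoplus_\mu H^*_c(\cS_\mu,\cE)$. For $\cE=\IC_\lambda$ this space has the character of the simple module of highest weight $\lambda$ \cite{MV}. In \cite{V} the operator
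$$\mathbf e_i:H_c^*(\cS_\mu,\cE)\to H^*_c(\cS_{\mu+\alpha_i},\cE)$$
comes from the first Chern class of the determinant bundle $\mathcal L_i$ on the Grassmannian of the $i$-th minimal Levi subgroup, acting on the constant term of $\cE$. The operator $\mathbf h_i$ is $\mu_{\alpha_i}$ on the summand $\mu$, and $\mathbf f_i$ completes the $\mathfrak{sl}_2$-triple. The theorem of \cite{V} is that these operators define an action of $G^\vee$.

\subsection{}
Fix $N>0$ with $N(\Lambda,\Lambda)\subset2\ZZ$, and let $A$ be the local ring of $\QQ[q^{1/N}]$ at $q^{1/N}=1$. Put $q_\alpha=q^{d_\alpha}$ and $[2]=q+q^{-1}$. Let $\bU$ be the $A$-subalgebra of $U_q(\mathfrak g^\vee)$ generated by the $E_i,F_i,K_i^{\pm1}$, with
$$\Delta E_i=E_i\otimes K_i^{-1}+1\otimes E_i,\qquad\Delta F_i=F_i\otimes1+K_i\otimes F_i.$$
Let $\Rep\bU$ be the category of type one weight modules which are free of finite rank over $A$. A Hom space in it is saturated among linear maps and has the classical rank, so it commutes with the specialization $q=1$. Hence each object is a direct sum of the lattices $V(\lambda)$ in the simple modules. By the Lefschetz decomposition, $F_i$ is determined by $E_i$ and the weights, and a weight-preserving map which commutes with $E_i$ commutes with $F_i$.

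Let $\Pi$ be the set of minuscule fundamental weights, except in types $E_8,F_4,G_2$, where $\Pi=\{\theta\}$. Every $V(\nu)$ is a summand of a tensor product of modules $V(\lambda)$, $\lambda\in\Pi$. The global basis of such a $V(\lambda)$ consists of vectors $v_\eps$, $\eps\in W\lambda$, and, if $\lambda=\theta$, of vectors $h_i$, $i\in I_s$, of weight $0$. Put $(h_i,h_i)=[2]$, $(h_i,h_j)=1$ if $i,j$ are adjacent, and $(h_i,h_j)=0$ otherwise. By \cite[5A]{J} the nonzero matrix coefficients of the $E_i$ are given by
\begin{equation*}\tag{a}
E_iv_\eps=v_{\eps+\alpha_i}\ \ (\eps_{\alpha_i}=-1),\qquad E_iv_{-\alpha_i}=h_i,\qquad E_ih_j=(h_j,h_i)v_{\alpha_i}\ \ (i,j\in I_s).
\end{equation*}
Braverman and Gaitsgory \cite{BG} put a crystal structure on the set $\mathbf B(\lambda)$ of Mirkovi\'c--Vilonen cycles and identified it with the crystal of $V(\lambda)$. Thus $\mathbf B(\lambda)$ indexes this basis.

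\subsection{}
Let $R=A[z^\gamma:\gamma\in\Lambda]$. It is graded by $\Lambda/2\Lambda$, and we call this degree the \emph{parity}. Let $R^\ev$ be the part of parity zero and $S=(R^\ev)^W$. Put
$$\tau_\mu(z^\gamma)=q^{(\gamma,\mu)}z^\gamma,\qquad\{\alpha,n\}=z^\alpha q_\alpha^n-z^{-\alpha}q_\alpha^{-n},\qquad\ell_\mu=z^\mu q^{(\mu,\mu)/2}.$$
Let $Q$ be obtained from $R$ by inverting all $\{\beta,n\}$, $\beta\in\Phi$, $n\in\ZZ$, and $R_\alpha$ by inverting those with $\beta\ne\pm\alpha$. Then $R=\bigcap_\alpha R_\alpha$.

For a Weyl chamber $\cC$, let $a_\cC$ be the expansion of $a\in Q$ in which the denominators are inverted as series in the $z^\beta$ with $\beta$ positive on $\cC$. We say that $a$ is \emph{bounded} if $a_\cC$ is supported in the dual cone $\cC^*$ for every $\cC$. Its \emph{limit} $\lim a\in A$ is then the constant term of the expansion for the dominant chamber. The bounded elements form a ring $B$, stable under $W$ and the $\tau_\mu$. We have $B\cap R=A$, and $\lim$ is a $\tau_\mu$-invariant homomorphism. Call $\xi\in\alpha^\perp$ \emph{generic} if the only weights orthogonal to $\xi$ lie in $\QQ\alpha$.

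\begin{lem}
(a) Let $a\in B\cap R_\alpha$, and let $\xi\in\alpha^\perp$ be generic in a wall of $\cC$. Then every nonconstant term $z^\gamma$ of $a_\cC$ has $(\gamma,\xi)>0$. In particular, if $a$ is a function of $z^\alpha$, then $a\in A$.

(b) If $a\in B+R_\alpha$ for each root $\alpha$, then $a\in B+R$.
\end{lem}

\begin{proof}
An element of $R_\alpha$ has the same expansion in two chambers $\cC,\cC'$ adjacent along $\alpha^\perp$. This gives (a), because $\cC^*\cap\cC'^*\cap\QQ\alpha=\{0\}$.

For (b), fix $\gamma\neq0$. The chambers with $\gamma\notin\cC^*$ are those which meet the half-space $(\gamma,\cdot)<0$, so they form a connected set for adjacency. By the hypothesis, $z^\gamma$ has the same coefficient $f_\gamma$ in $a_\cC$ for all of them. Take $\xi$ orthogonal to no nonzero weight. The expansions in the chambers of $\xi$ and $-\xi$ show that almost all $f_\gamma$ vanish. Then $a-\sum f_\gamma z^\gamma$ is bounded.
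\end{proof}

\subsection{}
We consider $S$-bimodules $M$ which are finitely generated and projective on the left. We write $RM$, $R_\alpha M$, $QM$ for the extensions of scalars on the left. We require a decomposition $QM=\bigoplus_{\mu\in\Lambda}M_\mu$ such that $f\in S$ acts from the right on $M_\mu$ by $\tau_\mu(f)$. The \emph{support} of $x\in QM$ is the set of weights $\mu$ with $x_\mu\ne0$. The action of $W$ and the parity on $Q$ extend to $QM$, and $M$ is the set of $W$-invariant elements of parity zero in $RM$. Put
$$M[\mu]=\{x_\mu:\ x\in RM\text{ is supported on weights}\geq\mu\}.$$
This $R$-module plays the role of $H^*_c(\cS_\mu,\cE)$.

The convolution is $M\star M'=M\otimes_SM'$. We have $Q(M\star M')=\bigoplus M_\nu\otimes M'_{\nu'}$, where $x\otimes fx'=\tau_\nu(f)x\otimes x'$, and $W$ acts diagonally. In an $n$-fold product, a tensor of vectors of weights $\eps_1,\dots,\eps_n$ has \emph{multiweight} $(\eps_1,\eps_1+\eps_2,\dots)$. Multiweights are ordered termwise. Let $\ell$ act on $M_\mu$ by $\ell_\mu$, and put $L=\ell^2$, $L_\mu=\ell_\mu^2$. Note that $\ell(x\otimes x')=\ell x\otimes\ell x'$.

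\subsection{}
Let $\Gr'$ be the affine Grassmannian of the adjoint loop group with real affine roots $\alpha+nd_\alpha\delta$, $\alpha\in\Phi$. It is $\Gr$ if $G$ is simply laced. Otherwise it is a twisted Grassmannian with the same extended affine Weyl group, see \cite{Z}. The simply connected group $H$ with root system $\Phi$ acts on it. For an $H\times\GG_m$-variety $Y$, where $\GG_m$ is a finite cover of the loop rotation, let $K(Y)$ be the equivariant $K$-theory with scalars extended to $A$. We put $e^\gamma=z^{2\gamma}$ and $e^\delta=q^2$, so that $K(\mathrm{pt})=S$.

For $\lambda\in\Pi$, the $K$-theory of the partial flag variety of $H$ attached to $\lambda$ is
$$K_\lambda=\Big\{\sum_{\eps\in W\lambda}f_\eps1_\eps:\ f_\eps\in R^\ev,\ f_{w\eps}=wf_\eps\Big\}.$$
If $\lambda$ is minuscule, this flag variety is the Schubert variety $Y_\lambda\subset\Gr'$, and $1_\eps$ has weight $\eps$. The Schubert variety of $\theta$ is resolved by a $\mathbb P^1$-bundle $Y_\theta$ over the flag variety. Put $\zeta=\sum_{\beta\in\Phi_s}(z^{2\beta}q^2-1)1_\beta$ and $D=K_\theta/\zeta K_\theta$. Restriction to the two sections gives
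$$K(Y_\theta)=\{(f,f')\in K_\theta\times K_\theta:\ f=f'\text{ in }D\},$$
where $f$ has the weights $\beta\in\Phi_s$ and $f'$ has weight $0$. By the K\"unneth formula \cite[Ch.~5]{CG}, the convolution variety $Y=Y_{\lambda_1}\tilde\times\cdots\tilde\times Y_{\lambda_n}$ satisfies $K(Y)=K(Y_{\lambda_1})\star\dots\star K(Y_{\lambda_n})$. The operator $L$ is the tensor product by the determinant bundle of $\Gr'$, suitably normalized. Hence $L^{\pm1}$ preserves $K(Y)$ and all its bimodule summands.

The tangent weights of $Y_\lambda$ at $\eps\in W\lambda$ are the $\alpha+nd_\alpha\delta$ with $0\le n<\eps_\alpha$. Put
$$e_\eps=\prod_{\alpha>0}\ \prod_{0\le n<\eps_\alpha}\{\alpha,n\},\qquad\tilde e_\eps=\prod_{\alpha\in\Phi}\ \prod_{0\le n<\eps_\alpha}\{\alpha,n\}.$$

\begin{lem}
Let $M^k$ be a summand of $K(Y_{\lambda_k})\oplus S^r$, and let $M=M^1\star\dots\star M^n$.

(a) If $\mu$ is minimal in the support of $x\in RM$, then $x_\mu\in M[\mu]$. The $R$-module $M[\mu]$ is projective. For $\eps\in W\lambda$ we have $K(Y_\lambda)[\eps]=Re_\eps1_\eps$.

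(b) A component of $x\in RM$ of minimal multiweight lies in $M^1[\eps_1]\otimes\dots\otimes M^n[\eps_n]$. Each element of this tensor product can be completed to an element of $RM$ by terms of larger multiweight.
\end{lem}

\begin{proof}
The claims pass to summands, so let $M=K(Y)$, where we allow points as factors. The torus of $H$ has finitely many fixed points on $Y$. Use the Bia\l ynicki-Birula cells whose normal weights are the positive ones. They are the same for all regular dominant cocharacters, and the weight of an ample bundle on $\Gr'$ is monotone along the flow. So the closure of the cell of a fixed point only contains fixed points of greater or equal multiweight. The structure sheaves of these closures form a triangular basis of $RM$, with the Euler classes of the normal spaces on the diagonal. This gives (a). It also gives (b), with the span of the leading components of the basis in place of the tensor product. Filtering by the first entry of the multiweight, then by the second, and so on, identifies this span with the tensor product, because the factors are flat over $S$.
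\end{proof}

\section{Construction of the operators $\bE_i$, $\bF_i$, $\bK_i$}

\subsection{}
If $\lambda$ is minuscule, put $M_\lambda=K(Y_\lambda)$. In types $E_8,F_4,G_2$ we construct in 3.3--3.5 a projective $S$-module $P$, with a basis $(h_i)_{i\in I_s}$ of $QP$, and a surjection $\psi:P\to D$. We give $P$ the weight $0$ and put
$$M_\theta=\{(f,x)\in K_\theta\times P:\ f=\psi(x)\text{ in }D\}.$$
Schanuel's argument gives an isomorphism of bimodules
\begin{equation*}\tag{a}
M_\theta\oplus K_\theta\simeq K(Y_\theta)\oplus P,
\end{equation*}
where both added summands have weight $0$. So $M_\theta$ differs from $K(Y_\theta)$ by skyscrapers, just as $\IC_\theta$ differs from the direct image of the constant sheaf of a resolution.

Fix $o:I\to\ZZ$ such that $o(i)-o(j)$ is odd when $i,j$ are adjacent. For $\lambda\in\Pi$ put $o(\lambda)=o(j)$, where $w_0\lambda=-\omega_j$. The \emph{frame} of $M_\lambda$ is the basis of $QM_\lambda$ formed by the vectors
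$$v_\eps=\ell_\eps^{\,o(\lambda)}e_\eps1_\eps\qquad(\eps\in W\lambda),$$
together with the $h_i$ if $\lambda=\theta$. A \emph{product} is a bimodule $M=M_{\lambda_1}\star\dots\star M_{\lambda_n}$ with $\lambda_k\in\Pi$. Its frame $(v_p)$ is the tensor product of the frames, indexed by $p\in\mathbf B(\lambda_1)\times\dots\times\mathbf B(\lambda_n)$. We identify the $A$-span $\cV$ of the frame with $V(\lambda_1)\otimes\dots\otimes V(\lambda_n)$.

A vector or a map is \emph{bounded} if its coefficients in the frames are bounded. Put
$$V_\mu(M)=\{a\in M[\mu]:\ a\text{ is bounded}\},\qquad V(M)=\bigoplus_\mu V_\mu(M).$$
In 5.3 we describe $V(M)$ without frames, by the Poincar\'e pairing. Let $\cP_q$ be the monoidal category of products and bounded bimodule maps, completed under finite sums and summands. The functor $V$ extends to $\cP_q$.

\subsection{}
Fix $i\in I$, and put $\alpha=\alpha_i$, $m=\mu_\alpha$. Lift $a\in M[\mu]$ to $\tilde a\in RM$ supported on weights $\ge\mu$. The operator $L/L_\mu-1$ is a first Chern class in $K$-theory, and it kills the weight $\mu$. By Lemma 1.5(a) the component of weight $\mu+\alpha$ of $(L/L_\mu-1)\tilde a$ lies in $M[\mu+\alpha]$. We have $\ell_{\mu+\alpha}/\ell_\mu=z^\alpha q_\alpha^{m+1}$. So the class of this component,
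\begin{equation*}\tag{a}
\partial_ia=\{\alpha,m+1\}\,\tilde a_{\mu+\alpha}\ \in\ M[\mu+\alpha]\big/(z^\alpha q_\alpha^{m+1}-1),
\end{equation*}
does not depend on the lift. Let $\bK_i$ act on $V_\mu(M)$ by $q^{(\alpha_i,\mu)}$.

\begin{thm}
(a) Let $M\in\cP_q$. Then $M[\mu]=R\otimes_AV_\mu(M)$. For $a\in V_\mu(M)$, the class $\partial_ia$ has a unique representative $\bE_ia$ in $V_{\mu+\alpha_i}(M)$. There is a unique operator $\bF_i$ of weight $-\alpha_i$ with $[\bE_i,\bF_i]=(\bK_i-\bK_i^{-1})/(q_{\alpha_i}-q_{\alpha_i}^{-1})$. The operators $\bE_i,\bF_i,\bK_i$, $i\in I$, define an action of $\bU$ on $V(M)$.

(b) If $M$ is a product, $\lim:V(M)\to\cV$ is an isomorphism of $\bU$-modules. The functor $V:\cP_q\to\Rep\bU$ is a monoidal equivalence.

(c) For each $\cE\in\cP_G$ there is $M\in\cP_q$, unique up to isomorphism, such that the completion of $RM$ at $z=q=1$ is isomorphic to the completion of $H^*_{T\times\GG_m}(\Gr,\cE)$, compatibly with the weights. The isomorphism induces $V(M)\otimes_A\CC\simeq H^*(\Gr,\cE)$. After a rescaling of the weight spaces, $\bE_i$, $\bF_i$, $[\bE_i,\bF_i]$ specialize to $\mathbf e_i,\mathbf f_i,\mathbf h_i$.

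(d) Let $M$ be a product, and let $\St(p)\in V(M)$ have limit $v_p$. The $\ZZ[q^{\pm1}]$-span of the $\St(p)$ is stable under the divided powers of the $\bE_i,\bF_i$. The $\St(p)$ give a crystal basis at $q=0$, with crystal $\mathbf B(\lambda_1)\otimes\dots\otimes\mathbf B(\lambda_n)$. Duality in $K$-theory induces an involution of $V(M)$, see 5.2. It fixes a unique element $b_p\in\St(p)+\sum_rq\ZZ[q]\St(r)$, and the $b_p$ form the global basis.
\end{thm}

\subsection{}
Part (c) contains the theorem of \cite{V}, and the whole statement answers the question raised in the abstract of that paper. One cannot simply deform the operators of \cite{V} while keeping the isotypic decompositions of the constant terms. For instance, take $G=PGL_3$ and $\cE=\IC_\theta$. On the zero weight space, the projectors to the three-dimensional summands for $i=1,2$ have a product of trace $1/4$. In the quantum module this trace is $1/[2]^2$.

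At $q=1$, the action of Chern classes was studied over $\ZZ$ by Yun and Zhu \cite{YZ}, and Nakajima \cite{N} gave a related construction in affine type $A$. Gaitsgory \cite{Ga} reaches the quantum group through twisted Whittaker sheaves. Elias \cite{E}, and Elias and Thomas \cite{ET}, reach it in type $A$ through a deformed Cartan matrix. The closest work is that of Cautis and Kamnitzer \cite{CK}, from which we take the idea that $q$ is the loop parameter in $K$-theory; see also \cite{EE}. For $SL_n$ they identify the $K$-theoretic convolution category with a category of equivariant modules over the quantum function algebra. They point out that they lack an analogue of top homology which would single out $\Rep\bU$. Boundedness provides one. We do not use the results of these papers.

The growth condition is modelled on the degree axiom for the $K$-theoretic stable envelopes of Maulik and Okounkov \cite{O}. For minuscule products, Proposition 4.3 is a variant of their existence theorem. The cohomological envelopes of slices are studied in \cite{D}. Formula (3.3.a) is the dynamical Weyl group of \cite{EV}, whose rational form was found on $\Gr$ in \cite{BF1,GR}. Twisted loop groups serve a similar purpose in \cite{BF2}. The description of canonical bases by duality in $K$-theory goes back to Lusztig \cite{L2}, and was related to stable envelopes by Hikita \cite{H}.

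\section{The minuscule and quasi-minuscule cases}

\subsection{}
If $\eps\in W\lambda$ and $\eps_{\alpha_j}=-m\le0$, the definitions give
\begin{equation*}\tag{a}
v_{s_j\eps}=\{\alpha_j,0\}\cdots\{\alpha_j,m-1\}\,s_j(v_\eps).
\end{equation*}

\begin{lem}
A frame vector of weight $\mu$ has a parity $\kappa$ with $\kappa_{\alpha_i}\equiv o(i)\mu_{\alpha_i}$ modulo $2$ for all $i$. In particular $\kappa$ only depends on $\mu$.
\end{lem}

\begin{proof}
The claim is additive under convolution, and the $h_i$ will have parity zero. It holds for $v_{w_0\lambda}$, because $e_{w_0\lambda}=1$. Suppose that it holds for $v_\eps$ in (a). Then $v_{s_j\eps}$ has parity $s_j\kappa+m\alpha_j\equiv\kappa+(1+o(j))m\alpha_j$. If $(\alpha_j)_{\alpha_i}$ is odd, then $1+o(j)\equiv o(i)$. So the claim holds for $s_j\eps=\eps+m\alpha_j$.
\end{proof}

Adding $1$ to $o$ multiplies all frames, and $V(M)$, by $\ell$. This does not change the matrix of a weight-preserving map. It does not change that of $\partial_i$ either, since $\ell_{\mu+\alpha}\equiv\ell_\mu$ in (2.2.a). So we may assume that $o(i)$ is even whenever we work with a single index $i$.

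\subsection{}
Fix $i$ with $o(i)$ even. Put $\alpha=\alpha_i$, $s=s_i$ and $\{n\}=\{\alpha,n\}$. Call an element \emph{$\alpha$-even} if its homogeneous components have parities $\kappa$ with $\kappa_\alpha$ even. The frame vectors are $\alpha$-even. An $\alpha$-even $f\in R_\alpha$ satisfies $sf\equiv f$ modulo $\{0\}$.

\begin{lem}
For $\lambda\in\Pi$, the module $R_\alpha M_\lambda$ is a direct sum of pieces of the following types.

(0) $R_\alpha v$, with $sv=v$.

(1) The $f_-x_-+f_+x_+$ with $f_\pm\in R_\alpha$ and $f_-\equiv f_+$ modulo $\{0\}$. Here $x_-=v_-$ and $x_+=sx_-=v_+/\{0\}$.

(2) The $f_-x_-+f_0x_0+f_+x_+$ with $f_-\equiv f_0$, $f_-\equiv f_+$, $f_0\equiv f_+$ modulo $\{-1\}$, $\{0\}$, $\{1\}$ respectively. Here $x_-=v_-$, $x_0=sx_0=h/\{-1\}$ and $x_+=sx_-=v_+/(\{0\}\{1\})$.

The vectors $v$, the pairs $(v_-,v_+)=(v_\eps,v_{\eps+\alpha})$ and the triple $(v_-,h,v_+)=(v_{-\alpha},h_i,v_\alpha)$ are the bases of the summands in a decomposition of $V(\lambda)$ under $E_i,F_i$.
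\end{lem}

\begin{proof}[Proof for minuscule $\lambda$]
By localization to the fixed locus of $\ker\alpha$, the module $R_\alpha K_\lambda$ is defined by the congruences $f_\eps\equiv f_{s\eps}$ modulo $\{0\}$. If $\eps_\alpha\le0$, then $v_\eps$ is an $\alpha$-even unit of $R_\alpha$ times $1_\eps$. Now apply (3.1.a).
\end{proof}

\subsection{}
In the rest of this section the type is $E_8$, $F_4$ or $G_2$. Then $w_0=-1$, and the roots are primitive in $\Lambda$. Let $F=\bigoplus_{i\in I_s}Rh_i$, with $h_i$ of parity zero. Let $s_i$ act semilinearly on $QF$ by
\begin{equation*}\tag{a}
s_ih_j=h_j-\frac{\{\alpha_i,0\}}{\{\alpha_i,-1\}}(h_j,h_i)h_i\quad(i\in I_s),\qquad s_ih_j=h_j\quad(i\notin I_s).
\end{equation*}
For $i\in I_s$, it fixes $\eta_i=h_i/\{\alpha_i,-1\}$ and the vectors of $\bigoplus Ah_j$ orthogonal to $h_i$. So $s_i^2=1$. The braid relation for two adjacent short roots $a,b$ reduces to the identity
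$$f_{a+b}(1-f_af_b)=f_a+f_b-[2]f_af_b,\qquad f_a=\{a,0\}/\{a,-1\}.$$
In the other braid relations, both sides are products of the same commuting matrices. Thus $W$ acts on $QF$.

Let $\p$ be a height one prime of $R$. By (a), if $\p$ contains no $\{\beta,1\}$ with $\beta\in\Phi_s$, all the lattices $(wF)_\p$ coincide, and we put $F^\pm_\p=F_\p$. If $\{\beta,1\}\in\p$, then $(wF)_\p$ is a lattice $F^+_\p$ for $w^{-1}\beta>0$, and a sublattice $F_\p^-$ of colength one for $w^{-1}\beta<0$. For $\beta=-\alpha_i$ we have $F^-_\p=F_\p$ and $F^+_\p=F_\p+R_\p\eta_i$. Put $F^\pm=\bigcap_\p F^\pm_\p$. Let $P\subset F^+$ and $C\subset F^-$ be the sets of $W$-invariant elements of parity zero.

Put $(fh_i,f'h_j)_*=f\,w_0(f')(h_i,h_j)$. This pairing is $W$-equivariant, because the matrix in (a) is self-adjoint and is inverted by $z\mapsto z^{-1}$. Since $w_0$ is central,
$$\langle x,x'\rangle=(x,w_0x')_*$$
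is a $W$-equivariant symmetric $Q$-bilinear form. It puts $F$ and $w_0F$ in duality, hence also $F^+$ and $F^-$.

\begin{lem}
The $S$-modules $C$ and $P$ are projective and dual to each other. We have $RC=F^-$ and $RP=F^+$.
\end{lem}

\begin{proof}
By (a), for each root $\beta$ the reflection $s_\beta$ acts trivially on the fibre of $F^\ev=\bigoplus R^\ev h_i$ at the generic point of $z^{2\beta}=1$. Take Macdonald's function $c=\prod\{\beta,1\}/\{\beta,0\}$, the product being over the positive short roots. For $x\in F^\ev$, the sum $\sum_ww(cx)$ lies in $F^-$ except for simple poles along the divisors $z^{2\beta}=1$. These poles are absent, because the sum is $s_\beta$-invariant. In the same way $\sum_ww(c)$ lies in $R\cap B=A$. It equals $|W|$ at $q=1$, so it is a unit. We get an $S$-linear projection $F^\ev\to C$, and $C$ is projective.

The ring $R^\ev$ is unramified over $S$ in codimension one outside the divisors $z^{2\beta}=1$. By the first remark, $(F^-)^\ev$ descends to $S$ at all primes of height one. As $RC$ and $F^-$ are reflexive, they are equal. The claims on $P$ follow by duality.
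\end{proof}

\subsection{}
For $\beta\in\Phi_s$ let $\p_\beta=(z^\beta q-1)$, with residue field $k_\beta$.

\begin{lem}
There is a unique $W$-equivariant family of isomorphisms $\psi_\beta:F^+_{\p_\beta}/F^-_{\p_\beta}\to k_\beta$ such that $\psi_{-\alpha_i}(\eta_i)=e_{-\alpha_i}$ for all $i\in I_s$. For $x,x'\in F^+_{\p_\beta}$ we have
\begin{equation*}\tag{a}
\tilde e_\beta\,\langle x,x'\rangle=-\psi_\beta(x)\psi_\beta(x')\quad\text{in }k_\beta.
\end{equation*}
\end{lem}

\begin{proof}
Let $w\alpha_i=\alpha_j$, and write $wv_{-\alpha_i}=cv_{-\alpha_j}$, so that $we_{-\alpha_i}=ce_{-\alpha_j}$. We must show that $wh_i\equiv ch_j$ modulo $\p_{-\alpha_j}$. By the usual induction on the length, $w$ is a product of elements of rank two parabolic subgroups, each taking a simple root to a simple root. So let $a=\alpha_i$, and let $b$ be another simple root. Write $\{\gamma+n\}=z^\gamma q^n-z^{-\gamma}q^{-n}$ and $r_\gamma=-\{\gamma+1\}/\{\gamma-1\}$. Formulas (3.1.a) and (3.3.a) give the following table.
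$$\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|c|c}
\text{order of }s_as_b&w&c&wh_a\text{ modulo }\p_{-wa}\\ \hline
2&s_b&1&h_a\\
3&s_as_b&-\frac{\{a+b\}}{\{a\}}&-\frac{\{a+b\}}{\{a+b-1\}}h_b\\
4&s_bs_as_b&-\frac{\{2a+b\}}{\{b\}}&r_{a+b}h_a\\
6&s_bs_as_bs_as_b&\frac{\{3a+b\}\{2a+b\}}{\{a+b\}\{b\}}&r_{a+b}r_{2a+b}h_a
\end{array}$$
In each line the two coefficients agree when $z^{wa}=q$. This proves the first claim.

It suffices to check (a) for $\beta=-\alpha_i$ and $x=x'=\eta_i$. The element $w=w_0s_i$ fixes $\beta$. Hence $w_0\eta_i=w\eta_i\equiv(we_\beta/e_\beta)\eta_i$ modulo $F^-_{\p_\beta}$. In $k_\beta$ we get
$$\frac{we_\beta}{e_\beta}\{\beta,1\}\langle\eta_i,\eta_i\rangle=\{\beta,1\}(\eta_i,\eta_i)_*=\frac{[2]}{\{\alpha_i,1\}}=-\frac1{\{\beta,0\}}.$$
Now $w$ exchanges the positive and the negative roots $\gamma$ with $\beta_\gamma=1$. So $\tilde e_\beta=\{\beta,0\}\{\beta,1\}\,e_\beta\,we_\beta$, and (a) follows.
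\end{proof}

\subsection{}
We can now define the map $\psi$ of 2.1.

\begin{lem}
The $\psi_\beta$ define an isomorphism $\psi:P/C\to D$.
\end{lem}

\begin{proof}
Let $x\in P$. The product $\langle x,x\rangle\prod_{\beta\in\Phi_s}\{\beta,1\}$ lies in $R$. By (3.4.a), $\psi_\beta(x)^2\prod_{\beta'\neq\beta}\{\beta',1\}$ lies in the factorial ring $R/\p_\beta$.

The product $\prod_{\beta'\ne\beta}\{\beta',1\}$ is squarefree in this ring. Indeed, the factor $\beta'=-\beta$ is $q^2-q^{-2}$, a uniformizer of $A$, and the other factors are squarefree and prime to it. A common divisor of the factors $\beta'$ and $\beta''$ would force a relation $n\beta+n'\beta'+n''\beta''=0$ with $q^{2(n+n'+n'')}=1$. Then three distinct roots of equal length would lie on an affine line, which is impossible.

Hence $\psi_\beta(x)\in R/\p_\beta$. By Lemma 3.1 the parity of $e_{-\alpha_i}$ lies in $\ZZ\alpha_i$. So $\psi_\beta(x)$ lies in the fraction field of the normal ring $R^\ev/(z^{2\beta}q^2-1)$, and therefore in this ring. Averaging over $W$ lifts the family $(\psi_\beta(x))$ to $K_\theta$. This defines $\psi$.

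The Euler characteristic is a perfect pairing on $K_\theta$. The parity of $\tilde e_\beta$ is $\beta$ times the Coxeter number, hence zero. Therefore $\sum_\beta f_\beta f'_\beta/\tilde e_\beta$ induces a perfect pairing on $D$ with values in $\operatorname{Frac}(S)/S$. By Lemma 3.3, $\langle\,,\rangle$ induces one on $P/C$. By (3.4.a), $\psi$ takes the second pairing to the opposite of the first, so $\psi$ is a split injection. Its cokernel is a summand of the domain $D$. It vanishes at the generic point of the support of $D$, because $\psi_\beta$ is bijective. So it is zero.
\end{proof}

\begin{proof}[Proof of Lemma 3.2 for $\theta$]
The description of $R_\alpha K_\theta$ in 3.2 is still valid. We compare the lattices at each height one prime $\p$ of $R_\alpha$. Unless $\alpha$ is short and $\p$ contains $\{1\}$ or $\{-1\}$, we have $R_\p M_\theta=R_\p K_\theta\oplus F_\p$, as required. In weight $0$ the pieces of type (0) are given by a basis of $h_i^\perp$ if $\alpha$ is short, and by the $h_j$ if $\alpha$ is long.

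At $\p_{-\alpha}$ we have $\ell_{-\alpha}\equiv1$. So the condition defining $M_\theta$ says that the coefficients of $v_{-\alpha}$ and $\eta_i$ are congruent. Both vectors have parity $\alpha$, by Lemma 3.1. Hence the same holds at the other prime containing $\{-1\}$. Applying $s$ gives the primes containing $\{1\}$.
\end{proof}

\section{Proof of the relations}

\subsection{}
In this section $M$ is a product. By 3.2, the matrix of $s_j:M_\nu\to M_{s_j\nu}$ is $\{\alpha_j,0\}^{\nu_{\alpha_j}}$ times an invertible matrix over $B$. This matrix and its inverse only have denominators $\{\alpha_j,n\}$. Let $\alpha=w\alpha_i>0$, so that $\alpha$ is not an inversion of $w^{-1}$. A reduced expression of $w$ shows the following.

\smallskip
(a) \emph{On each weight space the matrix of $w$ is invertible over $R_\alpha$, and it is a scalar multiple of an invertible matrix over $B$.}
\smallskip

Let $\alpha$ be simple, as in 3.2, and let $S_\alpha\subset R_\alpha$ be the ring of $s$-invariant $\alpha$-even elements. The pieces in Lemma 3.2 are stable under right multiplication by $S_\alpha$. For type (1) this follows from the congruence $sf\equiv f$. For type (2) it follows from (4.2.e) below. Thus $S_\alpha M$ is the tensor product over $S_\alpha$ of the $S_\alpha M_{\lambda_k}$, and $R_\alpha M$ is a direct sum of convolutions of pieces. In particular, $R_\alpha M$ is the direct sum of its components along the cosets of $\ZZ\alpha$ in $\Lambda$. By conjugation this holds for all roots. For $\alpha=w\alpha_i>0$ we deduce
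\begin{equation*}\tag{b}
R_\alpha M[\mu]=w\big(R_{\alpha_i}M[w^{-1}\mu]\big).
\end{equation*}

By (a), (b) and Lemma 3.2, we have $R_\alpha M_\theta[0]=\bigoplus R_\alpha h_j$ for all $\alpha$. So $M_\theta[0]=\bigoplus Rh_j$. Lemma 1.5 now gives an $R$-basis $(\tilde v_p)$ of $RM$ with
\begin{equation*}\tag{c}
\tilde v_p=v_p+\text{terms of larger multiweight}.
\end{equation*}
We call a map of this shape \emph{unitriangular}. The $(\tilde v_p)_\mu$, with $p$ of weight $\mu$, form a basis of $M[\mu]$.

\subsection{}
Keep the notation of 3.2, and put $u=z^\alpha$, $t=q_\alpha$.

\begin{lem}
There is a $Q$-linear map $\St_\alpha:QM\to QM$ with the following properties.

(a) It is unitriangular, its coefficients are functions of $u$, and $\St_\alpha(R_\alpha\cV)=R_\alpha M$.

(b) Its weight-preserving part $J_\alpha$ is bounded, with limit the identity.

(c) If $v\in\cV_\mu$ and $m=\mu_\alpha$, then $\{m+1\}\St_\alpha(v)_{\mu+\alpha}=J_\alpha(E_iv)$.

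(d) Let $M'$ be another product, and let $\varphi:\cV\to\cV'$ preserve the weights and commute with $E_i$. Then $J'_\alpha\varphi J_\alpha^{-1}$ commutes with $s$ and takes $R_\alpha M$ into $R_\alpha M'$.
\end{lem}

\begin{proof}
We treat each convolution of pieces separately. The pieces of type (0) do not shift $u$, and we omit them.

First take $n$ pieces of type (1). The frame is indexed by the sequences $\eps\in\{\pm1\}^n$. Put $m_k=\eps_1+\dots+\eps_k$, and define $m'_k$ in the same way for $\eps'$. Let $y_k$ act on $v_{\eps'}$ by $(ut^{m'_{k-1}})^{-\eps'_k}$. For $n=1$, the vectors $g=v_-+v_+/\{0\}$ and $y_1g$ form an $s$-invariant $\alpha$-even basis. So in general the squarefree monomials in the $y_k$, applied to $g^{\otimes n}$, form a basis. Hence so do the vectors
$$\St_\alpha(v_\eps)=\prod_{\eps_k=1}(ut^{m_{k-1}}-y_k)\,g^{\otimes n}
=\sum_{\eps'}\frac{\prod_{\eps_k=1}\big(ut^{m_{k-1}}-(ut^{m'_{k-1}})^{-\eps'_k}\big)}{\prod_{\eps'_k=1}\{m'_{k-1}\}}\,v_{\eps'}.$$
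If $m'_k<m_k$ for some $k$, the first such $k$ gives a zero factor. The coefficient of $v_\eps$ is $1$. This proves (a).

Each factor in the numerator has degrees between $-1$ and $1$ in $u$, and it is a multiple of $u$ if $\eps_k'=-1$. This proves (b). It also shows that the left side of (c) is bounded. Only the sequences $\eps'$ obtained by changing one sign $\eps_l=-1$ contribute to its limit, and they contribute
$$\lim\ \{m+1\}/\{m_{l-1}\}=t^{-(\eps_{l+1}+\dots+\eps_n)}.$$
So the limit is $E_iv_\eps$. As in 2.2, the left side of (c) lies in $R_\alpha M[\mu+\alpha]$. Its image under $J_\alpha^{-1}$ thus has coefficients in $B\cap R_\alpha$ which are functions of $u$. They are constant by Lemma 1.3(a). This proves (c). The same argument shows that a bimodule map $\chi$ between such convolutions, whose matrix is a bounded function of $u$, satisfies
\begin{equation*}\tag{$*$}
\chi J_\alpha=J'_\alpha\lim\chi.
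\end{equation*}

Now take two pieces of type (1), with highest weights $\omega_i$ and $\alpha-\omega_i$. Put
\begin{align*}
h&=J_\alpha(v_{-+}+tv_{+-})=v_{-+}+\tfrac{\{-1\}}{\{0\}}v_{+-},\\
v&=J_\alpha(v_{-+}-t^{-1}v_{+-})=v_{-+}-\tfrac{\{1\}}{\{0\}}v_{+-}.
\end{align*}
Then $sv=v$, and the convolution has the basis
\begin{equation*}\tag{e}
g\otimes g=v_{--}+\frac h{\{-1\}}+\frac{v_{++}}{\{0\}\{1\}},\qquad h+\frac{t+t^{-1}}{\{1\}}v_{++},\qquad v_{++},\qquad v.
\end{equation*}
Since $(t+t^{-1})\{0\}=\{1\}+\{-1\}$, it is the direct sum of a piece of type (2) and a piece of type (0). The inclusions and projections are bounded functions of $u$, and their limits commute with $E_i$.

The limits of the inclusion and the projection of the piece of type (0) are the cup and the cap of $U_t(\mathfrak{sl}_2)$. They generate all intertwiners between tensor powers of the two-dimensional module, by the first fundamental theorem at $t=1$ and Nakayama's lemma. The matrices of $s$ and $\St_\alpha$ only depend on $n$. So ($*$) proves (d) when there are no pieces of type (2).

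In general, (e) exhibits a convolution of pieces as a summand of one without pieces of type (2). Let $\iota,\pi$ be the inclusion and the projection, with limits $\iota_0,\pi_0$, and use the map $\pi\St_\alpha\iota_0$. In the product formula, the terms which keep the multiweight of the original factors form the tensor product of the maps $J_\alpha$ of these factors. So this map is unitriangular, and (a), (b), (c) follow. By ($*$) for $\chi=\iota\pi$, its weight-preserving part $\pi J_\alpha\iota_0$ has the inverse $\pi_0J_\alpha^{-1}\iota$. Hence (d) follows from the previous case, applied to $\iota_0'\varphi\pi_0$.
\end{proof}

\subsection{}
We now pass from one root to all of them.

\begin{prop}
There is a bounded, weight-preserving, unitriangular map $J:QM\to QM$ with limit the identity, such that $J(R\cV_\mu)=M[\mu]$ and $J(\cV_\mu)=V_\mu(M)$.
\end{prop}

\begin{proof}
For $\alpha=w\alpha_i>0$ put $J_\alpha=wJ_{\alpha_i}w^{-1}$. By (4.1.a) and (4.1.b) this map is bounded, and $J_\alpha(R_\alpha\cV_\mu)=R_\alpha M[\mu]$. It is unitriangular, since $J_{\alpha_i}$ only raises multiweights by multiples of $\alpha_i$.

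Start with $x=(\tilde v_p)_\mu=\sum x_rv_r$. Run through the indices $r$ above $p$ in an order which refines that of the multiweights. Suppose that the coefficients before $r$ are bounded. The coefficient of $v_r$ in $J_\alpha^{-1}x$ lies in $R_\alpha$, and it differs from $x_r$ by a bounded function. So $x_r\in B+R_\alpha$ for all $\alpha$. By Lemma 1.3(b), we can subtract an $R$-multiple of $(\tilde v_r)_\mu$ from $x$ so that $x_r$ becomes bounded with limit $0$.

Let $Jv_p$ be the final vector. These vectors form a basis of $M[\mu]$. As $J^{-1}$ is bounded and $B\cap R=A$, they also form an $A$-basis of $V_\mu(M)$.
\end{proof}

\subsection{}
Return to the notation of 4.2, and fix a coset $c$ of $\ZZ\alpha$ in $\Lambda$. Let $M[c]$ be the module of $c$-components of the elements of $RM$ supported on $c+\sum_j\mathbb N\alpha_j$. It is the analogue of the constant term along the $i$-th Levi subgroup. It is stable under $s$ and $L$, and the $c$-components of the $\tilde v_p$ with weight in $c$ form a basis.

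\begin{prop}
The map $JJ_\alpha^{-1}$ commutes with $s$, and $M[c]=JJ_\alpha^{-1}\St_\alpha(R\cV_c)$.
\end{prop}

\begin{proof}
Let $R'$ be obtained from $R$ by inverting the nonzero polynomials in $u$. For $\nu\neq\nu'$ in $c$, the difference $L_\nu-L_{\nu'}$ is a unit of $R'$. Applying polynomials in $L$ shows that $R'M[c]=\bigoplus_{\nu\in c}R'M[\nu]$. So $X=J^{-1}M[c]$ lies in $R'\cV_c$, and the matrix $\sigma$ of $J^{-1}sJ$ has entries in $R'$. Put $X_0=J_\alpha^{-1}\St_\alpha(R\cV_c)$, and let $\sigma_0$ be the matrix of $J_\alpha^{-1}sJ_\alpha$.

Take $\xi\in\alpha^\perp$ generic in the wall of the dominant chamber, and grade $R'$ by $\deg z^\gamma=(\gamma,\xi)$. Then $\sigma_0$ has degree $0$, and $X_0$ has a basis of degree $0$. The matrix $\Omega=J_\alpha^{-1}J$ is invertible over $B\cap R_\alpha$. By Lemma 1.3(a), its expansion in increasing degrees starts with $1$. Its expansion in decreasing degrees starts with a matrix $\Omega_\infty$ which is invertible over $A$. The same holds for $s(\Omega)$, because $s\xi=\xi$. Now $\sigma=\Omega^{-1}\sigma_0\,s(\Omega)$. So $\sigma$ has no terms of negative or positive degree, and $\sigma=\sigma_0$.

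If $x\in X$, then $\Omega x\in R_\alpha X_0$. So the term of lowest degree of $x$ lies in $X_0$, and its term of highest degree lies in $X_\infty=\Omega_\infty^{-1}X_0$. We show by descending induction on $\mu\in c$ that $X$, $X_0$, $X_\infty$ have the same elements supported on weights $\ge\mu$. In all three modules, the $\mu$-components of these elements form $R\cV_\mu$. Given $v\in\cV_\mu$, choose such an $x\in X$ with $x_\mu=v$. If its lowest term has negative degree, this term is supported on weights $>\mu$. By induction it lies in $X$, and we subtract it. We do the same if the highest term has positive degree. After finitely many steps $x$ has degree $0$, so it lies in $X_0\cap X_\infty$. This completes the induction.
\end{proof}

\subsection{}
We prove (a) and (b) of the theorem. Let $v\in\cV_\mu$. By Proposition 4.4, $Jv$ has a lift supported on weights $\geq\mu$ whose $c$-component is $JJ_\alpha^{-1}\St_\alpha(v)$. By Lemma 4.2(c), the class $\partial_i(Jv)$ is represented by $J(E_iv)$. The representative in $V_{\mu+\alpha}(M)$ is unique, by Proposition 4.3. Hence $\bE_i=JE_iJ^{-1}$, with the same map $J$ for all $i$. This proves (a) for products, and the first claim of (b). A bounded bimodule map preserves $V$ and commutes with the $\partial_i$, so it is $\bU$-linear. Therefore (a) holds on $\cP_q$.

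The functor $V$ is faithful, because $V(M)$ spans $QM$. It is monoidal, because $\lim(\chi\star\chi')=\lim\chi\otimes\lim\chi'$. To see that it is full, let $\varphi:\cV\to\cV'$ be $\bU$-linear, and put $\chi=J'\varphi J^{-1}$. This map is bounded. By Lemma 4.2(d) and Proposition 4.4, it commutes with each $s_i$ and takes $R_{\alpha_i}M$ into $R_{\alpha_i}M'$. So it takes $R_\alpha M$ into $R_\alpha M'$ for all roots $\alpha$, and $RM$ into $RM'$.

The map $J$ preserves the parity. Indeed, a homogeneous component of $Jv_p$ of another parity lies in $V(M)$ and has limit $0$. By Lemma 3.1, $\chi$ also preserves the parity. Hence $\chi(M)\subset M'$, and $\chi$ is a morphism of $\cP_q$. Thus $V$ is full. It is essentially surjective by 1.2.\qed

\section{The specializations $q=1$ and $q=0$}

\subsection{}
We prove (c). A hat denotes the completion at $z=q=1$, over $\CC$. The invariant form and the formulas $z^\gamma=\exp(\gamma/2)$, $q=\exp(\delta/2)$ identify $\hat R$ with the completion of $H^*_{T\times\GG_m}(\mathrm{pt})$. Each $\{\alpha,n\}$ becomes a unit times an affine root of the untwisted loop group of $G$. So the description in 1.5 identifies $\hat K(Y_\lambda)$ with the completed $G\times\GG_m$-equivariant cohomology of the corresponding variety over $\Gr$. In the simply laced case this is the Chern character.

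Write $\hat H(\cE)$ for the completion of the bimodule $H^*_{G\times\GG_m}(\Gr,\cE)$. We have $\hat M_\lambda\simeq\hat H(\IC_\lambda)$ for minuscule $\lambda$. By (2.1.a) and the decomposition theorem, $\hat M_\theta\oplus\hat S^a\simeq\hat H(\IC_\theta)\oplus\hat S^b$ for some $a,b$. The ranks in weight $0$ give $a=b$. By the Krull--Schmidt theorem, $\hat M_\theta\simeq\hat H(\IC_\theta)$. Equivariant cohomology takes convolution to the tensor product of bimodules \cite{BeF}. So $\hat M\simeq\hat H(\cE)$ if $M$ is a product and $\cE=\IC_{\lambda_1}\star\dots\star\IC_{\lambda_n}$.

Now let $\hat RM\simeq\hat R\hat H(\cE)$ be any weight-preserving isomorphism. By the parity vanishing in 1.1, the filtration by semi-infinite orbits has free quotients, so it is the filtration by supports. Hence $\hat RM[\mu]$ is the completed $T\times\GG_m$-equivariant cohomology of $\cE$ with compact supports on $\cS_\mu$. Reducing modulo the maximal ideal gives
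$$V_\mu(M)\otimes_A\CC\simeq H^*_c(\cS_\mu,\cE).$$
Let $\alpha=\alpha_i$. The class $c_1(\mathcal L_i)$ acts on the equivariant cohomology with compact supports of $\cS_\mu\cup\cS_{\mu+\alpha}$, by scalars $c_\mu$ and $c_{\mu+\alpha}$ on the two weight components. So $\mathbf e_ia$ is the reduction of $(c_{\mu+\alpha}-c_\mu)\tilde a_{\mu+\alpha}$. The difference $c_{\mu+\alpha}-c_\mu$ is $\alpha+(\mu_\alpha+1)d_\alpha\delta$ times a nonzero constant which only depends on $i$. By (2.2.a), $\bE_i$ specializes to a nonzero constant multiple of $\mathbf e_i$. We remove these constants by rescaling the weight spaces by a character of $\Lambda$. Then $\bF_i$ specializes to $\mathbf f_i$, by uniqueness.

It remains to treat summands. Let $\cE$ be a convolution as above, and let $\pi$ be an idempotent of $\cE$. By 1.2 and part (b), there is an idempotent $\pi'$ of $M$ in $\cP_q$ which induces the same map on $H^*(\Gr,\cE)$. The endomorphism $\pi\pi'+(1-\pi)(1-\pi')$ of $\hat RM$ preserves the weights. It is the identity on the reduction of each $\hat RM[\mu]$, so it is invertible. It identifies the images of $\pi'$ and $\pi$. Every object of $\cP_G$ is a sum of such images $\pi\cE$, which proves the existence in (c). The character of $V(M)$ is determined by $\cE$, so the uniqueness follows from (b).\qed

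\subsection{}
We prove (d). We have $\St(p)=Jv_p$. So the claims on divided powers and on crystals follow from (b) and from Kashiwara's tensor product theorem \cite{Ka}.

Let $f\mapsto\bar f$ be the involution of $Q$ which inverts $q^{1/N}$ and the $z^\gamma$. It preserves $B$ and takes $\{\alpha,n\}$ to $-\{\alpha,n\}$. For $a=\sum a_pv_p\in M_\mu$ put
$$\bar a=\sum\bar a_pv_p,\qquad\mathbb Da=(-1)^{\hgt(\mu-\mu_0)}\bar a,$$
where $\mu_0$ is the lowest weight of $M$. The product $e_\eps$ has $\hgt(\eps-w_0\lambda)$ factors. So on $K_\lambda$ the map $\mathbb D$ takes a vector bundle to its dual tensored by $L^{o(\lambda)}$. It preserves $P$ by (3.3.a), and it commutes with $\psi$ by the formula for $\psi_{-\alpha_i}(\eta_i)$. Thus $\mathbb D$ preserves each $M_\lambda$, hence each product. Therefore $a\mapsto\bar a$ preserves $V(M)$. This is the involution in (d). It commutes with $\bE_i$, by (2.2.a).

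Write $M=M'\star M_\lambda$. If $a\in V(M')$, then $a\otimes v_{w_0\lambda}$ lies in $V(M)$. Its limit is $(\lim a)\otimes v_{w_0\lambda}$, and the involution takes it to $\bar a\otimes v_{w_0\lambda}$. These vectors generate $V(M)$ under the $\bE_i$. Lusztig's involution of a tensor product \cite[27.3]{L1} has the same two properties; his conventions are obtained from ours by putting $v=q^{-1}$ and reversing the factors. By induction on $n$, the two involutions agree. The last claim of (d) is now \cite[27.3.2]{L1}.\qed

\smallskip
By \cite[27.1--27.2]{L1}, the $b_p$ induce the global bases of the simple subquotients of $V(M)$, and every simple module arises in this way.

If the $\lambda_k$ are minuscule, then $\tilde v_p$ can be taken to be a monomial times the structure sheaf of the closure of the cell $p$. The construction of $J$ then works over $\ZZ[q^{\pm1/N}]$. So, up to a monomial in $z$, both $\St(p)$ and $b_p$ come from integral $K$-theory classes with this sheaf as leading term. In types $E_8,F_4,G_2$ we have constructed $M_\theta$ only over $A$, and we do not claim the corresponding statement. Nor do we claim that the $b_p$ specialize to the basis dual to the Mirkovi\'c--Vilonen cycles: the two bases differ in general \cite[Appendix]{BKK}.

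\subsection{}
Finally, we describe $V(M)$ without frames. Pair the weight spaces of $M_\lambda$ orthogonally, by the localization formula $\langle1_\eps,1_\eps\rangle=L_\eps^{-o(\lambda)}/\tilde e_\eps$ and by the form of 3.3 in weight $0$. On a product take the tensor product of these pairings. For minuscule factors this is the Poincar\'e pairing of $Y$, twisted by a square root of a line bundle.

\begin{prop}
An element $a\in M[\mu]$ lies in $V_\mu(M)$ if and only if $\langle a,a\rangle\prod_{\alpha>0}\{\alpha,0\}^{-\mu_\alpha}$ is bounded.
\end{prop}

\begin{proof}
The Gram matrix of the frame for this normalized form is bounded. At $q=1$ its value on $v_\eps$ is $(-1)^{\hgt(\lambda-\eps)}$. At $q=1$ the element $w_0$ acts on the $h_i$ by $-1,1,-1$ in types $E_8,F_4,G_2$, that is, by $(-1)^{\hgt\theta}$. So at $q=1$ the Gram matrix on $M_\mu$ is constant and definite. Its constant term in each chamber is therefore anisotropic over $A$. Hence, along any direction orthogonal to no nonzero weight, the order of the normalized square of $a$ is twice the order of $a$.
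\end{proof}

\end{document}
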